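# Topological self-joinings of Cartan actions up to the critical order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbb Z^r$, $r\ge2$, act on a torus $X$ by a Cartan action with a totally irreducible element. Lindenstrauss and Wang proved that the closed invariant subsets of $X^2$ are homogeneous when $r\ge3$, and gave a counterexample when $r=2$. We classify the closed invariant subsets of $X^k$ for every $k\le r$. For $k<r$ they are homogeneous. For $k=r$ they are homogeneous apart from finitely many orbits of an explicit arithmetic type. Both thresholds are sharp.

## 1. Introduction

Consider a faithful Cartan action of $\mathbb Z^r$, $r\ge2$, on $\mathbb T^d$ that contains a totally irreducible element. By [LW, Proposition 2.2] it has the following model. There is a number field $K$ of degree $d$ whose set $I$ of archimedean places has $r+1$ elements. Put
$$V=K\otimes\mathbb R=\bigoplus_{v\in I}V_v,\qquad V_v=\mathbb R\text{ or }\mathbb C.$$
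The torus is $X=V/\Gamma$ for a lattice $\Gamma\subset K$. The acting group is a torsion-free finite-index subgroup $\Lambda$ of the unit group of $K$. It contains a *totally irreducible* unit, meaning one with no nonzero power in a proper subfield. We let $\Lambda$ act diagonally on $X^k$. The $v$-component of $\tau\in V^k$ is written $\tau_v$.

For a $K$-subspace $W\subset K^k$, let $X_W$ be the image of $W\otimes\mathbb R$ in $X^k$. A *flat* is a set $z+X_W$ with $z$ a torsion point.

### Previous results

Berend [B], extending Furstenberg's theorem, proved that closed invariant sets are finite unions of flats when $k=1$. Lindenstrauss and Wang [LW, Theorem 1.5] proved this for $k=2$, $r\ge3$. For $k=r=2$ they constructed non-homogeneous orbit closures but gave no classification. I know of no later classification for these actions. Einsiedler and Lindenstrauss [EL, §1.1] describe the reducible case as much less understood than the totally irreducible one, and refer to [LW].

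There are related results for semigroups of integers. Meiri and Peres [MP] showed that closed $\times2,\times3$-invariant subsets of $\mathbb T^k$ have integer dimension. Maucourant [Mau] found non-homogeneous orbit closures in $\mathbb T^{2q}$ for $q$ generators. Yu [Y] characterized the dense $\times2,\times3,\times5$ orbits in $\mathbb T^2$.

### New results

Let $(\kappa^v)_{v\in I}$ be affinely independent points of $K^r$. The associated *simplex point* is the image in $X^r$ of the vector whose $v$-component is $(\kappa^v)_v$ for each $v$. For $a\in I$, let $Y_a\subset X^r$ be the flat defined by the affine span of $\{\kappa^v:v\ne a\}$. The examples in [LW, §6] correspond to the triangles $(\beta,0),(0,\beta),(0,0)$.

**Theorem 1.**

**(a)** If $k<r$, every closed invariant subset of $X^k$ is a finite union of flats.

**(b)** Every closed invariant subset of $X^r$ is a union of finitely many flats and finitely many orbits of simplex points. The orbit closure of a simplex point $x$ is
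$$\overline{\Lambda x}=\Lambda x\ \sqcup\ \bigcup_{a\in I}\Lambda Y_a,$$
and it is not a finite union of flats.

**(c)** If $k>r$, then $X^k$ has continuum many orbit closures.

Thus all closed invariant sets are homogeneous exactly when $k<r$, and there are only countably many exactly when $k\le r$.

Part (a) is new for $3\le k<r$. The classification in (b) is new for every $r$. Its case $r=2$ completes the classification of two-fold self-joinings begun in [LW]. Part (c) is an easy variant of the constructions in [Mau, LW], included to show sharpness.

**Corollary 2.** Let $k\le r$. A point of $X^k$ has dense orbit unless it lies in a proper flat, or $k=r$ and it is a simplex point. For each $\epsilon>0$, the points whose orbits are not $\epsilon$-dense form a finite union of proper flats and, if $k=r$, orbits of simplex points.

Indeed, the points whose orbit misses some open $\epsilon$-ball form a proper closed invariant set. This extends [LW, Theorem 1.6] to all $k\le r$.

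### Outline

We first enclose the positive-dimensional flats of a proper invariant set $A$ in a finite union $E$ of proper subgroups. A descent argument then moves any point of $A\setminus E$ to a simpler point of $A\setminus E$. It extends the controlled recurrence of [LW, §5] and proves (a).

For $k=r$, the last step of the descent has only a rank-one action available. Measure rigidity shows that the relevant rank-one orbits spend most of their time near $E$ (§5). A counting argument shows that the remaining times are very sparse (§6). Linear forms in logarithms then confine those times to a bounded interval, which forces a simplex point (§7). Linear forms in logarithms were used earlier in this circle of problems in [BLMV].

## 2. Preliminaries

After scaling $\Gamma$ and pulling back by a finite cover, we may assume that $\Gamma=\mathcal O$, the ring of integers. Such covers map flats to flats and simplex points to simplex points.

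Write $|\tau|=\max_v|\tau_v|$ and $d_v=\dim_{\mathbb R}V_v$. For $T\subset I$, put $V_T=\bigoplus_{v\in T}V_v$, and let $\tau_T$ be the projection of $\tau$ to $V_T^k$. If $T\ne I$, then $V_T\cap K=0$. So we may regard $V_T^k$ as a subset of $X^k$, and
$$z\text{ torsion},\quad \tau\in V_T^k,\quad z+\tau=0\quad\Longrightarrow\quad z=\tau=0.\tag{2.1}$$

A *form* is a nonzero linear form with coefficients in $\mathcal O$. It defines maps $V^k\to V$ and $X^k\to X$. The characters of $X^k$ are $\mathbf e(\operatorname{Tr}\ell(\cdot))$, where $\mathbf e(t)=e^{2\pi it}$ and $\ell$ has coefficients in the inverse different $\mathfrak d^{-1}$.

The map $\lambda(u)=(\log|u_v|)_v$ embeds $\Lambda$ as a lattice in
$$\mathcal H=\Big\{s\in\mathbb R^I:\sum_v d_vs_v=0\Big\}.$$
Fix $\rho_0$ and, for each $s\in\mathcal H$, a unit $u(s)\in\Lambda$ with $|\lambda(u(s))-s|\le\rho_0$.

The *$s$-weighted components* of $\eta\in V$ are the numbers $e^{s_v}|\eta_v|$, and $|\eta|_s$ is their maximum. For $y\in X$, let $\|y\|_s$ be the minimum of $|\eta|_s$ over the lifts $\eta\in V$ of $y$. Put $\|y\|=\|y\|_0$. Then $\|uy\|_s=\|y\|_{s+\lambda(u)}$, so $\|y\|_s$ is uniformly bounded. Since norms of algebraic integers are integers,
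$$\beta\in\mathcal O,\quad \prod_v(e^{s_v}|\beta_v|)^{d_v}<1\quad\Longrightarrow\quad\beta=0.\tag{2.2}$$
In particular, $y$ has at most one lift with $|\eta|_s<1/2$.

For a subfield $F$, let $\mathcal H_F$ be the span of $\lambda(\Lambda\cap F)$. A unit $u$ is totally irreducible exactly when $\lambda(u)$ avoids the finitely many spaces $\mathcal H_F$ with $F\neq K$. These are therefore proper subspaces of $\mathcal H$.

Let $\Lambda'\subset\Lambda$ have finite index. It acts ergodically on $X^k$, and its invariant subtori are the $X_W$. A discrete subgroup of $V_T^\times$ has rank at most $|T|$. Hence
$$\text{if }|T|<r,\text{ there are }u_n\in\Lambda'\setminus\{1\}\text{ with }(u_n)_T\to1.\tag{2.3}$$
If $T=I\setminus\{a,b\}$, we can also arrange $(u_n)_a\to0$ by taking inverses.

We use three published theorems. Part (a) needs only the first.

**Theorem W** (Wang [W, Theorem 1.7]). Let $\Lambda'$ be a torsion-free group of units of a number field $F$, and let $S$ be a set of archimedean places of $F$. Suppose the functionals $\log|\cdot|_i$, $i\in S$, have a common kernel of dimension at least $2$ in $\Lambda'\otimes\mathbb R$. Let $\langle S\rangle$ be the set of places whose functional vanishes on this kernel. Suppose $\Lambda'$ has totally irreducible elements for which all the $|\log|u|_i|$, $i\in S$, are arbitrarily small. Then each $y\in X_F=(F\otimes\mathbb R)/\mathcal O_F$ satisfies one of the following:

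- $\{uy:u\in\Lambda',\ |\log|u|_i|<1\text{ for }i\in S\}$ is dense;
- $y$ is a torsion point plus a vector supported on $\langle S\rangle$.

**Theorem EL** (Einsiedler–Lindenstrauss [EL, Theorem 1.3]). Let $\nu$ be an ergodic invariant probability measure for a $\mathbb Z^r$-action by toral automorphisms without virtually cyclic factors, $r\ge 2$. Then $\nu$ is the average of finitely many measures $\nu_j$ that are invariant and ergodic for a finite-index subgroup $\Lambda'$. Each $\nu_j$ is invariant under translation by a closed $\Lambda'$-invariant subgroup $G_j$. Its image modulo $G_j$ has zero entropy for every element of $\Lambda'$.

This applies to $X^k$, because $\Lambda$ acts faithfully on every nontrivial quotient group.

**Theorem M** (Baker's theory, in the form that follows from Matveev [Mat]). Let $F\subset\mathbb C$ be a number field and $G\subset F^\times$ a finitely generated group. There is $C$ such that
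$$\log|u\beta-1|\ge-C(1+\operatorname{ht}\beta)\log(2+\operatorname{ht}u)$$
whenever $u\in G$, $\beta\in F^\times$ and $u\beta\ne1$.

Here $\operatorname{ht}$ is the logarithmic height. On $\Lambda$ we have $\operatorname{ht}u\asymp|\lambda(u)|$.

## 3. Flats inside an invariant set

**Lemma 3.** Let $z$ be a torsion point and $\tau\in V_T^k$, with $|T|<r$. Let $W$ be the smallest $K$-subspace with $\tau\in W\otimes\mathbb R$. Then $z+X_W\subset\overline{\Lambda(z+\tau)}$.

*Proof.* Assume $\tau\neq0$. Let $\Lambda'$ be the stabilizer of $z$, and let $G$ be the closure of its image in $V_T^\times$. The orbit closure contains $z+G\tau$.

By (2.3), the Lie group $G$ contains a subgroup $\exp(\mathbb R\xi)$ with $\exp\xi=u_T$ for some unit $u\ne1$. Thus $\xi_v\ne0$ for every $v\in T$. Choose a totally irreducible $g\in\Lambda'$ such that the numbers $|g_v|$, $v\in T$, are distinct and greater than $1$. At a complex place, no nonzero power of $g_v$ is real.

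A nontrivial character of $X_W$ is given by some $\ell$ with $y=\ell(\tau)\ne0$. Put $\phi_n(t)=\operatorname{Tr}(g^n\exp(t\xi)y)$. Among the places with $y_v\ne0$, consider the one where $|g_v|$ is largest. Its term dominates, and $n\arg g_v$ is equidistributed if it is complex. Hence $|\phi_n'(0)|\to\infty$ along a set of $n$ of density one.

The functions $\phi_n'$ lie in a fixed finite-dimensional space of real analytic functions. After normalization, every subsequence therefore has a further subsequence converging in $C^1[0,1]$ to a function with finitely many zeros. Integration by parts away from those zeros gives $\int_0^1\mathbf e(\phi_n(t))\,dt\to0$ along our set. By Weyl's criterion, the curves $g^n\exp([0,1]\xi)\tau$ have dense union in $X_W$. ∎

We prove the classification by induction on $k\le r$, simultaneously for all finite-index subgroups of $\Lambda$. The case $k=0$ is trivial. From now on, fix a **proper** closed invariant set $A\subset X^k$. Let $Z$ be the union of all cosets $x+X_W\subset A$ with $W\ne0$.

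**Lemma 4.** There is a finite set $\mathcal F$ of pairwise non-proportional forms such that
$$Z\subset E:=\bigcup_{\ell\in\mathcal F}\ker\ell.$$

*Proof.* Proportional forms can be replaced by a common multiple, so only finiteness matters. Suppose it fails. There are countably many forms, so we can choose $x_n+X_{W_n}\subset A$, with $W_n\ne0$, such that each form vanishes at only finitely many $x_n$.

Pass to a subsequence along which each form vanishes on $W_n$ either for all large $n$ or for only finitely many $n$. The forms of the first kind cut out a subspace $W$ that contains $W_n$ for large $n$. Thus $W\ne0$. Comparing Fourier coefficients shows that the Haar measures of $X_{W_n}$ converge to that of $X_W$.

Let $\pi:X^k\to X^{k'}$, $k'<k$, be given by independent forms cutting out $W$. By the induction hypothesis, $\bigcup_{n\ge n_0}\Lambda\pi(x_n)$ is dense for every $n_0$. Taking limits shows that the closed invariant set $A_W=\{x:x+X_W\subset A\}$ maps onto $X^{k'}$.

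Since $X_W$ has finite index in $\ker\pi$, finitely many translates of $A_W$ cover $X^k$. Ergodicity gives $A_W=X^k$, a contradiction. ∎

Fix $\mathcal F$ and $E$. Lemma 3 gives
$$z\text{ torsion},\quad 0\ne\tau\in V_T^k,\quad |T|<r,\quad z+\tau\in A\quad\Longrightarrow\quad z+\tau\in E.\tag{3.1}$$

Moreover, **every torsion point $z\in A\setminus E$ is isolated in $A$.** This is the expansion argument of [B] and [LW, §4.1]. Suppose $z+\tau^n\in A$ with $0\ne\tau^n\to0$. We may assume that the largest component of $\tau^n$ is always at the place $i$. Take a unit that fixes $z$, expands $V_i$ and contracts every other $V_v$. Applying suitable powers of it gives a limit $z+\tau\in A$ with $0\ne\tau\in V_i^k$. Then $z\in Z$ by Lemma 3, a contradiction.

## 4. Descent and the proof of Theorem 1

For $T\ne I$ and $x\in X^k$, put
$$M_T(x)=\{\ell\in\mathcal O^k:\ell(x)\in V_T\},\qquad m_T(x)=k-\operatorname{rank}_{\mathcal O}M_T(x).$$
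If $m_T(x)=0$, then $x$ is a torsion point plus a vector in $V_T^k$.

For a sequence $(x_n)$, let $\Omega_T((x_n))$ be the set of limits of sequences $u_jx_{n_j}$, where $n_j\to\infty$ and $\lambda_v(u_j)$ is bounded for $v\in T$. Write $\Omega_T(x)$ if the sequence is constant. If $\ell(x)=z+\eta$, with $z$ torsion and $\eta\in V_T$, then every $p\in\Omega_T(x)$ satisfies
$$\ell(p)=uz+g\eta\quad\text{for some }u\in\Lambda,\ g\in V_T^\times.\tag{4.1}$$

**Lemma 5.** If $|T|\le r-2$ and $y\in X$, then $\Omega_T(y)$ contains a point of the form torsion plus $V_T$.

*Proof.* The space $\mathcal H^T=\{s\in\mathcal H:s_v=0\text{ for }v\in T\}$ has dimension at least $2$. Choose a minimal subfield $F$ with $\mathcal H^T\subset\mathcal H_F$.

Some ray in $\mathcal H^T$ avoids all $\mathcal H_{F'}$ with $F'\subsetneq F$. The lattice $\lambda(\Lambda\cap F)$ has points arbitrarily close to this ray and arbitrarily far out. These give totally irreducible units of $F$. So Theorem W applies to $\Lambda\cap F$, with $S$ the set of places below $T$. Only the coordinates in $T$ vanish on $\mathcal H^T$, so every place above $\langle S\rangle$ lies in $T$.

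An $F$-basis of $K$ contained in $\mathcal O$ gives an equivariant finite cover $X_F^{[K:F]}\to X$. Lift $y$ and apply Theorem W to its coordinates one after another, passing to a limit each time. By the argument for (4.1), a coordinate that has the required shape keeps it. ∎

The next lemma allows us to simplify a point while staying outside $E$.

**Lemma 6.** Let $x_n\notin E$, and assume one of the following:

1. $x_n=x$ is constant and $m=m_T(x)$;
2. $T=\emptyset$ and $m=k$.

Suppose $m+|T|\le r$ and $\Omega=\Omega_T((x_n))$ meets $E$. Then there are $q\in\Omega\setminus E$, $i\notin T$ and $\ell_0\in\mathcal F$ with $\ell_0(q)\in V_i\setminus\{0\}$. In case 1, also $m_{T\cup\{i\}}(q)<m$.

*Proof.* Put $M=M_T(x)$ in case 1 and $M=0$ in case 2. Choose $p\in\Omega\cap E$ for which $\mathcal F_p=\{\ell\in\mathcal F:\ell(p)=0\}$ is minimal, and fix $\ell_0\in\mathcal F_p$. Let $y_n\to p$ be a sequence as in the definition of $\Omega$.

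We have $\ell_0\notin KM$. Otherwise, in case 1, $\ell_0(x)$ would be a nonzero point of the form torsion plus $V_T$, and (4.1) and (2.1) would give $\ell_0(p)\ne0$.

Choose lifts $\zeta^n\to0$ of $\ell_0(y_n)$. In either case they do not lie in $V_T$. Along a subsequence there is therefore $i\notin T$ with
$$\delta_n:=|\zeta^n_i|=\max_{v\notin T}|\zeta^n_v|>0.$$

Put $B=I\setminus(T\cup\{i\})$. Then $|B|\ge m$, while $KM+K\ell_0$ has codimension $m-1$. For each of the finitely many families $(\ell_b)_{b\in B}$ in $\mathcal F$, we can thus fix a relation
$$\sum_{b\in B}c_b\ell_b=c\ell_0+\ell^*,\qquad c_b,c\in\mathcal O,\quad\ell^*\in M,\quad (c_b)\neq0.\tag{4.2}$$

Choose $L$ large and then $\theta>0$ small. In particular, require $\|\ell(p)\|>\theta$ for $\ell\in\mathcal F\setminus\mathcal F_p$. For a given $n$, call $s\in\mathcal H$ *safe* if $\|\ell(y_n)\|_s\ge\theta$ for all these forms. For large $n$, the point $0$ is safe.

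For $b\in B$, define a *step* $f^b\in\mathcal H$ with coordinates $0$ on $T$, $2L$ at $i$, and $L$ on $B\setminus\{b\}$. Its $b$-coordinate is at least $-2dL$.

*Claim.* Let $n$ be large. If $s$ is a safe sum of $j$ steps and $e^{2Lj}\delta_n<\theta$, then some $s+f^b$ is safe.

Suppose not. For each $b$ there are $\ell_b\in\mathcal F\setminus\mathcal F_p$ and a lift $\eta^b$ of $\ell_b(y_n)$ with $|\eta^b|_{s+f^b}<\theta\le|\eta^b|_s$. Hence
$$|\eta^b|_s<\theta e^{2dL},\qquad e^{s_b}|\eta^b_b|\ge\theta,\qquad e^{s_v}|\eta^b_v|<\theta e^{-L}\quad(v\in B\setminus\{b\}).$$
The point $\ell^*(y_n)$ has a lift $\eta^*\in V_T$ that is bounded independently of $n$. By (4.2), $\sum c_b\eta^b-c\zeta^n-\eta^*$ lies in $\mathcal O$. Its weighted components are $O(1)$ on $T$ and $O(\theta e^{2dL})$ elsewhere, so it vanishes by (2.2). Taking its component at a place $b$ with $c_b\ne0$ gives
$$\theta\ll\theta e^{-L}+e^{Lj}\delta_n\le\theta e^{-L}+\sqrt{\delta_n}.$$
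The implied constant depends only on the relations (4.2). This is impossible for large $L$ and $n$, which proves the claim.

We thus obtain safe sums $s^n$ of $j=j(n)$ steps with $\theta\le e^{2Lj}\delta_n<\theta e^{2L}$. The $i$-component of $u(s^n)\zeta^n$ is bounded above and below, and its other components tend to zero.

A limit point $q\in\Omega$ of $u(s^n)y_n$ therefore satisfies $\ell_0(q)\in V_i\setminus\{0\}$ and $\mathcal F_q\subset\mathcal F_p\setminus\{\ell_0\}$. Minimality gives $q\notin E$. Finally, $M_{T\cup\{i\}}(q)$ contains both $M$ and $\ell_0$. ∎

For $k=r$ we need two more statements, proved in §§5–7.

**Proposition 7.** Let $k=r$, $|T|=r-1$ and $x\in A$. Suppose that for each $v\in T$ some $\ell_v\in\mathcal F$ satisfies $\ell_v(x)\in V_v\setminus\{0\}$. Then $\Omega_T(x)$ meets $E$.

**Proposition 8.** Let $k=r$ and $z+\tau\in A\setminus E$, where $z$ is torsion, $\tau\ne0$, and $\tau_b=0$ for some $b$. Then $z+\tau$ is a simplex point and is isolated in $A$.

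### Proof of Theorem 1

We first show:

$(*)$ *Every closed invariant $A'\subset A$ with $A'\not\subset E$ contains a point that is isolated in $A$ and is a torsion point or, if $k=r$, a simplex point.*

Consider pairs $(x,T)$ with the following properties:

- $x\in A'\setminus E$ and $m_T(x)+|T|\le k$;
- for each $v\in T$, some $\ell_v\in\mathcal F$ has $\ell_v(x)\in V_v\setminus\{0\}$.

Such pairs exist, with $T=\emptyset$. The second property passes to $\Omega_T(x)$ by (4.1). Choose a pair with $m_T(x)$ minimal, and suppose $m_T(x)\ge1$.

By Lemma 6 and minimality, $\Omega_T(x)$ misses $E$. Proposition 7 then excludes $|T|=r-1$, a case that arises only for $k=r$. So $|T|\le r-2$. Apply Lemma 5 to $\ell(x)$ for a form $\ell\notin KM_T(x)$. This gives $p\in\Omega_T(x)$ with $m_T(p)<m_T(x)$, contradicting minimality.

Therefore $x=z+\tau$ with $z$ torsion, $\tau\in V_T^k$ and $|T|\le k$. If $\tau=0$, then $x$ is isolated by §3. Otherwise (3.1) forces $k=r$, and Proposition 8 applies. This proves $(*)$.

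*The classification.* Suppose $A\setminus E$ contains points $x_n$ from pairwise distinct orbits. The set $\Omega_\emptyset((x_n))$ is nonempty, closed and invariant, and contains no isolated point of $A$. By case 2 of Lemma 6 it is not contained in $E$. This contradicts $(*)$.

So $A\setminus E$ consists of finitely many orbits. Apply $(*)$ to the closure of each. An isolated point of an orbit closure lies on the orbit, so each of these orbits consists of torsion points or of simplex points.

It remains to treat $A\cap E$. The set $E$ is a finite union of flats $z+X_W$ with $\dim W=k-1$. Pull back $(A-z)\cap X_W$ by an equivariant finite cover $X^{k-1}\to X_W$, and apply the induction hypothesis to the stabilizer of $z$. It follows that $A\cap E$ is a finite union of flats.

*Orbit closures of simplex points.* A simplex point $x$ lies in no proper flat. Indeed, $\ell(x)=0$ would force all the $\ell(\kappa^v)$ to be equal, contrary to affine independence.

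For $a\ne b$, put $T=I\setminus\{a,b\}$. Write $x=z+\tau$, where $z$ is the image of $\kappa^b$ and $\tau_v=(\kappa^v-\kappa^b)_v$. Then $x\in Y_a+\tau_a$. Every sequence of distinct units has a subsequence tending to zero at some place $a$. So all accumulation points of $\Lambda x$ lie in $\bigcup_a\Lambda Y_a$.

Conversely, (2.3) gives $z+\tau_T\in\overline{\Lambda x}$, and then Lemma 3 gives $Y_a\subset\overline{\Lambda x}$. The closure has infinitely many isolated points, so it is not a finite union of flats.

*Part (c).* Take $x=(t_v)_{v\in I}\in X^{r+1}\subset X^k$ with $t_v\in V_v\setminus\{0\}$. On its orbit, all $r+1$ coordinates are nonzero. At each accumulation point, one of them vanishes. Thus distinct orbits of this kind have distinct closures, and there are continuum many of them. ∎

## 5. Edges have long gaps

From now on $k=r$. Implied constants may depend on $\Lambda,A,\mathcal F$ and the parameter $C$ below, but not on $R$ or the point considered. The number $R$ is always large in terms of these data. The symbols $C',C''$ denote constants that are large in terms of $C$.

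Fix places $a\ne b$ and put $T=I\setminus\{a,b\}$. Define $\omega\in\mathcal H$ by $\omega_a=1/d_a$, $\omega_b=-1/d_b$, and $\omega_v=0$ on $T$. Put $u_t=u(t\omega)$.

**Definition.** A *$(C,R)$-edge in direction $(a,b)$* is a point $x\in A$, together with an ordering of $T$, forms $\ell_v\in\mathcal F$ and lifts $w^v$ of $\ell_v(x)$ for $v\in T$, such that
$$|w^v|\le C,\qquad |w^v_v|\ge C^{-1},\qquad |w^v_{v'}|\le R^{-1}\ \ (v'\in T,\ v'>v),\qquad |w^v_a|,|w^v_b|\le e^{-2R}.$$

Fix a nonzero $(c_v)\in\mathcal O^T$. The vector $\eta=\sum c_vw^v$ has a component of size $\asymp1$ at the largest $v$ with $c_v\ne0$. For $|t|\le R$, any lift of $\sum c_v\ell_v(x)$ with sufficiently small $|\cdot|_{t\omega}$ would equal $\eta$, by (2.2). Thus
$$\Big\|\sum_v c_v\ell_v(x)\Big\|_{t\omega}\gg1\qquad(|t|\le R).\tag{5.1}$$
Since $\mathcal F$ is finite, it follows that the $\ell_v$ are independent. Let $\pi=(\ell_v)_{v\in T}:X^r\to X^T$, and let $\mu$ be Haar probability measure on $X^T$.

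Call $\ell\in\mathcal F$ *transversal* if it is outside the span of the $\ell_v$. This span has codimension one, so it contains a nonzero combination of any two distinct members of $\mathcal F$. By (5.1), we can fix $0<\theta=\theta(C)<\min(1/2,1/C)$ with the following property. For each $|t|\le R$, at most one $\ell\in\mathcal F$ satisfies $\|\ell(x)\|_{t\omega}<\theta$, and that form is transversal. Put
$$J=\{t\in[-R,R]:\|\ell(x)\|_{t\omega}\ge\theta\text{ for all }\ell\in\mathcal F\}.$$

The *gaps* are the components of $[-R,R]\setminus J$. By connectedness, each gap has a single form $\ell$ and a single lift $\eta$ of $\ell(x)$ with $|\eta|_{t\omega}<\theta$ throughout it.

Let $N_C(R)$ be the maximum, over all $(C,R)$-edges, of the number of intervals $[j,j+1]$, $j\in\mathbb Z$, that meet $J$. Let $\gamma_C(R)$ be the infimum of the length of the longest gap. If there are no such edges, set $N_C(R)=0$ and $\gamma_C(R)=2R$.

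Bounds for these quantities also apply to subintervals. Indeed, if $|t|\le R$ and $R'\le R/C'$ is large, then $u_tx$ is a $(C',R')$-edge. Its gaps, translated by $t$, miss $J$, because $\theta(C')<1/C'$.

For $\mathcal N\subset X^T$, write $\mathcal N^\delta$ for its $\delta$-neighbourhood.

**Lemma 9.** There is $c>0$ such that every $(C,R)$-edge admits $g\in\Lambda$ with the following properties. We have $|\lambda(g)|\ll\log R$, and $\lambda_v(g)\ge c\log R$ for $v\in T$. With $\delta=R^{-c}$, every $\mathcal N\subset X^T$ satisfies
$$\#\{t\in\mathbb Z\cap[-R,R]:\pi(gu_tx)\in\mathcal N\}\ll R\big(\mu(\mathcal N^\delta)+\delta\big).\tag{5.2}$$

*Proof.* Put $P=\lfloor R^{\epsilon_1}\rfloor$ and $Q=P^{\epsilon_2}$, with $\epsilon_1,\epsilon_2>0$ small. The exponents $O(1)$ below do not depend on $\epsilon_1,\epsilon_2$. Define
$$\mathcal S=\{u\in\Lambda:|\lambda_v(u)|\le\rho_0+1\text{ for }v\in T\},\qquad \mathcal U=\{u\in\mathcal S:|d_a\lambda_a(u)|\le3R/2\}.$$
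Then $|\mathcal U|\asymp R$.

*Step 1: a unit close to $1$ on $T$.* The projections $(u_t)_T$ lie in a compact subset of $V_T^\times$. By the pigeonhole principle there is $u_*\ne1$ with
$$(u_*)_T=1+\xi,\qquad|\xi|\le P^{-3},\qquad|\lambda(u_*)|\ll P^{3d}.$$
Theorem M gives $|\xi_v|\ge P^{-O(1)}$ for every $v\in T$. Number the places of $T$ as $1,\dots,r-1$ in their given order. Choose $g_0\in\Lambda$ with $|\lambda(g_0)|\ll\log P$ and
$$|(g_0\xi)_v|\asymp P^{-(r-v)/(2r)}\qquad(v\in T).$$

*Step 2: adjusting the arguments at complex places.* We find $g=g_0g_1$, with $|\lambda(g_1)|\ll\log Q$, such that all but $O(R/Q)$ elements $u\in\mathcal U$ satisfy
$$|\operatorname{Re}\zeta|\ge Q^{-C_2}|\zeta|,\qquad \zeta=(gu\beta\xi w^v)_v,\tag{5.3}$$
for all $v\in T$ and all $\beta\in\mathfrak d^{-1}$ with $0<|\beta|\le Q$. Here $C_2$ is a large constant.

There is nothing to prove at real places. For complex $v$, put $\vartheta(\beta)=\beta_v/\overline{\beta_v}$. Failure of (5.3) means that $\vartheta(g_1u\beta)$ lies within $2Q^{-C_2}$ of a number depending only on $g_0\xi w^v$. There are two cases.

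Suppose first that the span of $\lambda(\Lambda\cap\ker\vartheta)$ does not contain $\omega$. Then only finitely many ratios of elements of $\mathcal S$ lie in $\ker\vartheta$. If $u,u'$ both fail for the same $\beta$, then either $u/u'$ is one of these ratios, or Theorem M gives $|\lambda(u/u')|\ge Q^{d+1}$, provided $C_2$ is large. There are $O(Q^d)$ choices of $\beta$. So $O(R/Q)$ elements fail, whatever $g_1$ is.

Otherwise, $\mathcal S$ lies in finitely many cosets of $\ker\vartheta$. Let $j_0$ be the number of pairs consisting of such a place and a value of $\vartheta$ on $\mathcal S$. Fix a totally irreducible unit $\varepsilon$, and consider
$$g_1=\varepsilon^{jn},\qquad 0\le j\le j_0,\qquad n=\lceil C_1\log Q\rceil.$$
The number $\vartheta(\varepsilon)$ is not a root of unity. For large $C_1$ and $j\ne j'$, comparing heights shows that $\vartheta(\varepsilon^{(j-j')n}\beta/\beta')\ne1$ for all permitted $\beta,\beta'$. By Liouville's inequality, its distance from $1$ is at least $Q^{-O(1)}$. For large $C_2$, each of the $j_0$ pairs therefore causes a failure for at most one $j$. Choose $j$ with no such failure.

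For small $\epsilon_2$ we have $|g_v|\ge P^2$ on $T$, as required.

*Step 3: equidistribution along progressions.* Let $u\in\mathcal U$ satisfy (5.3). Take a nontrivial character of $X^T$ with frequencies $\beta^v\in\mathfrak d^{-1}$, $|\beta^v|\le Q$, and put $y=\sum\beta^vw^v$. For $0\le j<P$, its phase at $\pi(guu_*^jx)$ is
$$\operatorname{Tr}(guu_*^jy)=\text{constant}+j\alpha+O(P^{-1}),\qquad\alpha=\operatorname{Tr}(gu\xi y_T).$$
Here we used $(1+\xi)^j=1+j\xi+O(|\xi|/P)$ at each place of $T$ separately. The places $a,b$ contribute $O(e^{-R/3})$ when $\epsilon_1$ is small.

Let $v$ be the largest place with $\beta^v\ne0$. By the norm bound, $|(\beta^v)_v|\gg Q^{-d}$. By (5.3), the entry $w^v_v$ thus contributes at least $Q^{-O(1)}P^{-(r-v)/(2r)}$ to $\alpha$ in absolute value. The places before $v$ contribute at most $Q^{O(1)}P^{-(r-v+1)/(2r)}$. The remaining entries contribute $O(Q/R)$, by the definition of an edge.

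Hence $P^{-2/3}\le|\alpha|\le1/2$, and the character has average $O(P^{-1/3})$ over $j$.

Put $\delta=Q^{-1/3}$. Take a $\delta^{-1}$-Lipschitz function between the indicators of $\mathcal N$ and $\mathcal N^\delta$. Its Fejér mean of degree $\asymp Q$ approximates it within $O(\delta)$. For small $\epsilon_2$, it follows that
$$\frac1P\#\{0\le j<P:\pi(guu_*^jx)\in\mathcal N\}\le\mu(\mathcal N^\delta)+O(\delta).$$
Sum over $u\in\mathcal U$, bounding the exceptional $u$ trivially. This gives (5.2), because $u_tu_*^{-j}\in\mathcal U$ for $|t|\le R$ and $j<P$, and $t\mapsto u_t$ has bounded fibres on $\mathbb Z$. ∎

**Lemma 10.** There is $c>0$ such that, uniformly over $(C,R)$-edges, the gaps of length at least $R^c$ have total length $2R-o(R)$. In particular,
$$\gamma_C(R)\ge R^c,\qquad N_C(R)=o(R).$$

*Proof.* There are finitely many directions and choices of forms, so we fix them.

*Step 1: a forbidden ball.* Suppose $x'\in A$, the point $\pi(x')$ is torsion, and $\ell(x')\in V_a\setminus\{0\}$ for a transversal $\ell$. The map $(\ell,\pi)$ has finite kernel. So $x'=z+\tau$ with $z$ torsion, $0\ne\tau\in V_a^r$ and $\pi(\tau)=0$.

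By (3.1) and (2.1), some member of $\mathcal F$ kills both $z$ and $\tau$. It is not transversal. Thus $\pi(x')$ lies in a fixed finite union of proper closed subgroups of $X^T$.

Choose a torsion point outside this union. By compactness, there are an open ball $U$ around it and $\epsilon_0>0$ with the following property. If $x'\in A$, $\ell$ is transversal, and $\ell(x')$ has a lift $\eta$ with
$$\theta e^{-2\rho_0-1}\le|\eta_a|\le\theta e^{2\rho_0+1},\qquad|\eta_v|\le\epsilon_0\quad(v\ne a),\tag{5.4}$$
then $\pi(x')\notin U$.

*Step 2: avoiding $U$ is exponentially unlikely.* Define $f\in\mathcal H$ by $f_a=0$ and $f_v=-1$ on $T$. Then $0<f_b\le d$. Put
$$\mathcal N_h=\{y\in X^T:u(jf)y\notin U\text{ for all integers }j\in[h,2h]\}.$$
Choose a trigonometric polynomial $\phi\ge0$ with $\int\phi\,d\mu<1$, such that $\phi\ge1$ outside the concentric ball of half the radius of $U$.

Restrict $j$ to multiples of a large fixed integer. In any sum $\sum_ju(jf)\beta_j$ of frequencies $\beta_j$ of $\phi$, the last nonzero term then dominates at the place $b$. So the integral of $\prod_j\phi(u(jf)y)$ is the product of the integrals. For large $h$ and $\delta\le e^{-3dh}$, this product is at least $1$ on $\mathcal N_h^\delta$. Therefore
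$$\mu(\mathcal N_h^\delta)\ll e^{-c_1h}\qquad(\delta\le e^{-3dh})\tag{5.5}$$
for some $c_1>0$.

*Step 3: intervals of intermediate length are rare.* Take $g$ from Lemma 9, and put
$$\mathcal B=\{g'\in\Lambda:|\lambda(g'/g)|\le\sqrt{\log R}\}.$$
Multiplication by $g'/g$ preserves $\mu$ and distorts distances by a factor $R^{o(1)}$. After halving the exponent in $\delta$, (5.2) therefore holds uniformly for all $g'\in\mathcal B$.

A *$g'$-interval* is a component of $\{t\in\mathbb R:\|\ell(g'x)\|_{t\omega}<\theta\}$ for a transversal $\ell$. Consider a bounded one of length at least $D$, with lift $\eta$. At its right endpoint, the weighted components of $\eta$ are equal to $\theta$ at $a$, less than $\theta$ on $T$, and at most $\theta e^{-D/2}$ at $b$.

Let $t$ be the integer part of that endpoint. If $h$ is large and $h\le D/(8d)$, then $u(jf)u_t\eta$ satisfies (5.4) for $h\le j\le2h$. Hence $\pi(g'u_tx)\in\mathcal N_h$.

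Take $h=\min\{D/(8d),\log(1/\delta)/(3d)\}$. By (5.2) and (5.5), the number of such right endpoints in $[-R,R]$ is
$$\ll R(e^{-c_2D}+R^{-2c_3})$$
for fixed small $c_2,c_3>0$. Now sum over dyadic $D$. For large $D_0$, the $g'$-intervals with length between $D_0$ and $R^{c_3}$ contain at most
$$O(RD_0e^{-c_2D_0})+o(R)\tag{5.6}$$
integers of $[-R,R]$.

*Step 4: measure rigidity.* Take any sequence of edges with $R\to\infty$. Let $\nu$ be a weak limit of the averages of the point masses at $g'u_tx$, over $g'\in\mathcal B$ and integers $|t|\le R$.

The sets $\mathcal B$ form a Følner sequence, so $\nu$ is an invariant measure on $A$. By (5.2), $\pi_*\nu$ is absolutely continuous. Ergodicity gives $\pi_*\nu=\mu$.

Almost every ergodic component of $\nu$ also projects to $\mu$. So does each of its pieces $\nu_j$ in Theorem EL, because $\mu$ is ergodic for finite-index subgroups. These pieces therefore have positive entropy. Each group $G_j$ is then infinite and contains some $X_W$ with $W\ne0$. Thus $\nu_j$ is supported in $Z$, and $\nu(E)=1$.

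The kernels of non-transversal forms are $\nu$-null, since $\pi_*\nu=\mu$. So for each fixed $D_0$, all but a proportion $o(1)$ of the pairs $(g',t)$ satisfy $\|\ell(g'x)\|_{t\omega}<\theta e^{-D_0}$ for some transversal $\ell$. For such a pair, $t$ lies in a $g'$-interval of length at least $D_0$.

Combine this with (5.6) and let $D_0\to\infty$ slowly. For some $g'\in\mathcal B$, the $g'$-intervals of length at least $R^{c_3}$ cover all but $o(R)$ of $[-R,R]$.

Finally, $\lambda_v(g')\ge0$ on $T$ and $|\lambda(g')|\ll\log R$. So after shortening each of these intervals by $O(\log R)$ at both ends, we have $\|\ell(x)\|_{t\omega}<\theta$ on it. The lemma follows for any $c<c_3$. ∎

*Proof of Proposition 7.* The point $x$ is a $(C,R)$-edge for all large $C$ and $R$. It has gaps by Lemma 10. Since $\theta(C)\to0$ as $C\to\infty$, the points $u_tx$ come arbitrarily close to $E$. ∎

## 6. Vertices and a counting argument

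**Definition.** A *$(C,R)$-vertex at $b$* is a point $x=z+\tau\in A$, where $z$ is torsion of order at most $C$ and
$$C^{-1}\le|\tau|\le C,\qquad|\tau_b|\le e^{-R},\qquad\|\ell(x)\|\ge C^{-1}\quad(\ell\in\mathcal F).$$

**Lemma 11.** For each $(C,R)$-vertex at $b$, there is a basis of forms $\ell_v\in\mathcal F$, $v\ne b$, such that
$$\ell_v(z)=0,\qquad|\ell_v(\tau)_v|\ge C^{-1},\qquad|\ell_v(\tau)_{v'}|\le e^{-H}\quad(v'\ne v),$$
where $H\gg\gamma_{C'}(R/10)$. Consequently, for every $a\ne b$ and every large $L\le H/2$, the point $x$ is a $(C'',L)$-edge in direction $(a,b)$, with lifts $\ell_v(\tau)$ and with $0\in J$.

*Proof.* First consider a limit $z+\tau$ of such vertices as $R\to\infty$. It lies in $A\setminus E$, and $\tau_b=0$. By (3.1), all other components of $\tau$ are nonzero.

For each $a\ne b$, (2.3) gives $z+\tau-\tau_a\in A$. By (3.1) and (2.1), some $\ell_a\in\mathcal F$ kills $z$ and $\tau-\tau_a$. It does not kill $\tau_a$, since $z+\tau\notin E$. These $r$ forms are therefore a basis.

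By compactness, every vertex with $R$ large has a basis killing $z$ whose off-diagonal entries are as small as we wish. The diagonal bound follows from $\|\ell_v(x)\|\ge1/C$. The entries at $b$ are $O(e^{-R})$.

Let $|\ell_a(\tau)_v|=e^{-h}$ be the largest of the remaining off-diagonal entries. If they all vanish, we are done. Otherwise $h$ is large and $v\in T=I\setminus\{a,b\}$. Put $u=u(s)$, where
$$s_v=h,\qquad s_{v'}=0\quad(v'\in T\setminus\{v\}),\qquad s_b=R/2.$$
Then $s_a\le-R/4$. The point $ux$ is a $(C',R')$-edge in direction $(a,b)$, with $R'=\min(R/10,e^{h/2})$. To see this, put $v$ first in the ordering, attach the form $\ell_a$ to $v$, and attach $\ell_{v'}$ to each other $v'\in T$.

Take a gap of this edge, with length $D\le2R'$, form $\ell$ and lift $\eta$. Since $\ell$ is transversal, it has a nonzero coefficient at $\ell_v$ in our basis. So $|\ell(u\tau)_v|\asymp e^h$. If $q$ is the order of $z$, then $q(\eta-\ell(u\tau))$ is thus a nonzero element of $\mathcal O$.

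At the midpoint of the gap, its weighted components are $O(e^h)$ at $v$, $O(1)$ on the rest of $T$, and $O(e^{-D/4})$ at $a$ and $b$. By (2.2), $D\ll h$.

Hence $\gamma_{C'}(R')\ll h$. Lemma 10 rules out $R'=e^{h/2}$. So $R'=R/10$, and the bound follows. ∎

**Ends of gaps are vertices.** On a $(C,R)$-edge, let $t\in J$ be the right endpoint of a gap of length at least $D$, with $D$ large. Let $\ell,\eta$ be the form and lift of this gap. Define $\tau\in V^r$ by
$$\ell(\tau)=u_t\eta,\qquad\ell_v(\tau)=u_tw^v\quad(v\in T).$$
Then $u_tx-\tau$ lies in the finite kernel of $(\ell,\pi)$. Also $|\tau|\asymp1$ and $|\tau_b|\ll e^{-D/2}$. So $u_tx$ is a $(C',D/3)$-vertex at $b$. Symmetrically, left endpoints give vertices at $a$.

Let $(\ell'_v)_{v\ne b}$ and $H$ be given by Lemma 11 for this vertex. Expanding $\ell_v$ in this basis gives
$$(u_tw^v)_v=(\kappa\,\ell'_v(\tau))_v+O(e^{-H})\qquad(v\in T),\tag{6.1}$$
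with $\kappa$ in a fixed finite subset of $K$. The left side has size $\asymp1$, so $\kappa\ne0$.

**Lemma 12.** For every $C$, we have $N_C(R)\le\exp\big((\log R)^{o(1)}\big)$.

*Proof.* Take a $(C,R)$-edge and fix $v\in T$. Put $L=\lceil C_1\log R\rceil$. Call a gap *long* if its length is at least $(\log R)^{C_2}$. We choose $C_1$ large and then $C_2$ large.

Let $t\in J$ be the right endpoint of a long gap. By Lemmas 10 and 11, its vertex has $H\ge2L$. So $u_tx$ is a $(C'',L)$-edge in the new direction $(v,b)$, with direction vector $\omega'$, say. We use this second edge to restrict the value of $\ell'_v(\tau)_v$.

On each gap of the second edge, the gap's form and the edge's $r-1$ forms make up a basis. Their values all have lifts with $|\cdot|_{t'\omega'}\ll1$ for $t'$ in that gap. Clearing denominators with a fixed integer $q\geq1$, we find that $y=q\ell'_v(u_tx)$ has such a lift as well. On an interval of length one, every point of $X$ has such a lift.

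We can therefore cut $[0,L]$ into $n\le2N_{C''}(L)+1$ intervals, with integer left endpoints $0=t_1<\dots<t_n$, so that $y$ has a lift $\eta^j$ of bounded weighted size on the $j$-th interval. Put $\eta^0=q\ell'_v(\tau)$.

Each $u(t_j\omega')(\eta^{j-1}-\eta^j)$ is a bounded element of $\mathcal O$, so it has $O(1)$ possible values. Moreover, $|\eta^n_v|\ll e^{-L/2}$. Summing the differences and using (6.1), we see that $(u_tw^v)_v$ lies within $O(e^{-L/2})$ of a set that is independent of $t$ and has at most
$$p=\sum_{n\le2N_{C''}(L)+1}\binom Ln C_3^{\,n+1}$$
elements, for a constant $C_3$.

By Theorem M, the numbers $(u_tw^v)_v$ belonging to distinct long gaps are $R^{-O(1)}$-separated. For large $C_1$, there are therefore at most $p+1$ long gaps. By Lemma 10 for subintervals, each interval in their complement has length $(\log R)^{O(1)}$. Thus
$$N_C(R)\le(\log R)^{O(1)}p.\tag{6.2}$$

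We apply this inequality twice. Lemma 10 gives $N_{C''}(L)=o(L)$, so $p=e^{o(L)}$. Hence $N_C(R)\le R^{o(1)}$ for every $C$. Using this improved bound for $N_{C''}(L)$ gives $\log p\le L^{o(1)}$, and (6.2) proves the lemma. ∎

Put $\Psi(D)=\exp((\log D)^{1/4})$. Since $\gamma_C(R)\gg R/(1+N_C(R))$, Lemma 12 has the following consequences for large $D$.

- **(S1)** On an edge, the part of $J$ in any interval of length at most $D$ is covered by at most $\Psi(D)$ unit intervals.
- **(S2)** In Lemma 11 we may take $H=D/\Psi(D)$, both for a $(C,D)$-vertex and for the end of a gap of length at least $D$.

## 7. Rigidity of vertices

**Lemma 13.** On a $(C,R)$-edge, let $t_1\le t_2$ be points of $J$ with $t_2-t_1\le\rho$, where $\rho\ge1$. Suppose that one gap of length at least $D$ ends at $t_1$, and another begins at $t_2$. Suppose $D$ is large and $H=D/\Psi(D)\ge3\rho$. Then for each $v\in T$ there is $\beta\in K^\times$ with
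$$\operatorname{ht}\beta\ll\rho,\qquad(u_{t_1}w^v)_v=\beta_v+O(e^{-H}).$$

*Proof.* The vertex at $t_1$ supplies a basis $\ell'_i$, $i\ne b$, and lifts $\eta^i$ of $\ell'_i(u_{t_1}x)$. We have $|\eta^i_i|\asymp1$, and all other components of $\eta^i$ are $O(e^{-H})$.

The vertex at $t_2$ supplies a form $\ell'_b$ attached to the place $b$. Multiply its lift by $u_{t_1}/u_{t_2}$. This gives a lift $\eta^b$ of $\ell'_b(u_{t_1}x)$ with $1\ll|\eta^b_b|\ll e^\rho$ and all other components $O(e^{-H})$.

These $r+1$ forms satisfy a relation $\sum_{i\in I}c_i\ell'_i=0$, with $c_b\ne0$ and all $c_i$ in a fixed finite subset of $\mathcal O$. So $\beta'=\sum c_i\eta^i$ lies in $\mathcal O$, and
$$\beta'_i=(c_i\eta^i)_i+O(e^{-H})\qquad(i\in I).$$
Its $b$-component is nonzero and $O(e^\rho)$, and its other components are $O(1)$. Hence $\operatorname{ht}\beta'\ll\rho$, and (2.2) gives $|\beta'_v|\gg e^{-2\rho}$.

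Since $H\ge3\rho$ is large, it follows that $c_v\ne0$. By (6.1), we may take $\beta=\kappa\beta'/c_v$. ∎

**Lemma 14.** On a $(C,R)$-edge, the set $J\cap[-\sqrt R,\sqrt R]$ has diameter $O(1)$.

*Proof.* A *$D$-cluster* is a maximal subset of $J$ not separated by a gap longer than $D$.

Suppose two points of $J\cap[-\sqrt R,\sqrt R]$ are at a large distance $D$. Let $\mathcal C$ be their $D$-cluster, and let $\Delta\ge D$ be its diameter. By (S1), $\Delta\le2D\Psi(\Delta)$. Hence $\Delta\le D^{3/2}\ll R^{3/4}$. In particular, $\mathcal C$ is flanked on both sides by gaps longer than $D$.

Put
$$\Theta=\exp((\log\Delta)^{1/3}),\qquad D_j=\Delta\Theta^{-j},\qquad1\le j\le j_1=\Big\lfloor\tfrac12(\log\Delta)^{2/3}\Big\rfloor.$$
Then $\sqrt\Delta\le D_j\le D$. Let $n_j$ be the number of $D_j$-clusters in $\mathcal C$. Each has diameter at most $2D_j\Psi(\Delta)$, so $n_1\ge2$.

We claim that, for $j<j_1$, at most one $D_j$-cluster in $\mathcal C$ is also a $D_{j+1}$-cluster. Suppose there are two, with left endpoints $t<t'$. Lemma 13 applies to both, with
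$$\rho=2D_{j+1}\Psi(\Delta),\qquad H=D_j/\Psi(D_j),\qquad \frac H\rho\ge\frac{\Theta}{2\Psi(\Delta)^2}.$$
Fix $v\in T$, let $\beta,\beta'$ be the resulting numbers, and put $u=u_{t'}/u_t$. Then
$$|(u\beta/\beta')_v-1|\ll e^{-H},\qquad\operatorname{ht}(\beta/\beta')\ll\rho,\qquad D_j\ll\operatorname{ht}u\ll\Delta.$$
Since $D_j/\rho$ is large, $u\beta/\beta'\ne1$. Theorem M now gives $H\ll\rho\log\Delta$, which is false for large $\Delta$. This proves the claim.

Consequently $n_{j+1}\ge2n_j-1$, and so $n_{j_1}\ge2^{j_1-1}$. But (S1) gives $n_{j_1}\le\Psi(\Delta)$. These bounds are incompatible for large $\Delta$. ∎

**Lemma 15.** For each $C$ there is a finite set $\mathcal K\subset K^r\setminus\{0\}$ with the following property. For every $(C,R)$-vertex $z+\tau$ at $b$, with $R$ large, and every $v\ne b$, there is $\kappa^v\in\mathcal K$ such that
$$|\tau_v-(\kappa^v)_v|\le\exp(-R^{1/3}).$$

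*Proof.* Choose $a\notin\{b,v\}$, which is possible because $r\ge2$. By Lemma 11 and (S2), the vertex is a $(C'',L)$-edge in direction $(a,b)$, with $L=R/(2\Psi(R))$ and $0\in J$.

By Lemma 14, the point $0$ lies in a cluster of bounded diameter flanked by gaps of length at least $\sqrt L/2$. Apply Lemma 13 with $\rho=O(1)$. There are only finitely many possibilities for $u_{t_1}$ and $\beta$. So $\ell_v(\tau)_v$ is within $O(\exp(-R^{2/5}))$ of the image of a fixed finite subset of $K^\times$.

The other coordinates $\ell_{v'}(\tau)_v$ are at most $e^{-2L}$ in absolute value. Inverting the basis of forms proves the lemma. ∎

*Proof of Proposition 8.* For some $C$, the point $p=z+\tau$ is a $(C,R)$-vertex for every $R$. Lemma 15 gives $\tau_v=(\kappa^v)_v$ with $\kappa^v\in K^r$, for all $v\ne b$. By Lemma 11, some basis of forms is diagonal on these vectors, with nonzero diagonal. So they are linearly independent. Put $\kappa^b=0$ and translate all the $\kappa^v$ by a lift of $z$ to $K^r$. This exhibits $p$ as a simplex point.

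Suppose $p$ is not isolated. Choose distinct points $x_n=z+\tau^n\in A$ with $\tau^n\to\tau$. After increasing $C$, each $x_n$ with $n$ large is a $(C,R)$-vertex whenever $e^{-R}\ge|\tau^n_b|$. If $\tau^n_b=0$, then Lemma 15 places $x_n$ in a finite set. So we may assume that $R_n=-\log|\tau^n_b|$ is finite. It tends to infinity.

Let $(\ell_v)_{v\ne b}$ be the diagonal basis for $p$. Along a subsequence, there is $a\ne b$ with $|\ell_a(\tau^n)_b|\asymp e^{-R_n}$. Take $T$ and $\omega$ for the direction $(a,b)$, and put $g_n=u(-d_bR_n\omega)$. Passing to a further subsequence, assume that $g_nz=z'$ and $g_n\tau^n\to\tau'$. We have $|(g_n\tau^n)_a|\ll e^{-R_n/2}$, so $\tau'_a=0$.

No form $\ell=\sum_{v\ne b}c_v\ell_v$ kills $\tau'$. If $c_v\ne0$ for some $v\in T$, then $\ell(\tau')_v\ne0$. Otherwise $\ell$ is proportional to $\ell_a$, and $\ell(\tau')_b\ne0$. By (2.1), $z'+\tau'\notin E$. Hence $g_nx_n$ is a $(C',R_n/3)$-vertex at $a$ for all large $n$.

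Fix $v\in T$ and apply Lemma 15 to both $x_n$ and $g_nx_n$. Comparing a nonzero coordinate gives
$$|(g_n\beta_n)_v-1|\ll\exp\big(-(R_n/3)^{1/3}\big),$$
with $\beta_n$ in a fixed finite subset of $K^\times$. But $\operatorname{ht}g_n\asymp R_n$, so $g_n\beta_n\ne1$ for large $n$. Theorem M then bounds the left side below by $R_n^{-O(1)}$. This contradiction proves Proposition 8 and completes the proof of Theorem 1. ∎
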